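\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint,enumitem}
\usepackage[parfill]{parskip}
\usepackage{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rC}{\mathrm{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
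\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}

\title[Unique continuation fails over the plane]{Unique continuation fails for $t$-independent elliptic and wave equations over the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 35B60, 35A02. Secondary: 35J15, 35L05, 93B05.}
\keywords{Unique continuation, transversally independent coefficients, wave equation, H\"older coefficients, Floquet solutions, approximate controllability}

\begin{document}

\begin{abstract}
Real elliptic equations in divergence form have the unique continuation property in the plane, however rough their coefficients are. In three dimensions the property can fail for H\"older continuous coefficients that depend on all three variables. We settle the case in between: it can already fail when the coefficients depend on two of the three variables. The same coefficients give a non-zero solution of a wave equation in two space dimensions that vanishes on one side of a line for all times. Hence, Tataru's uniqueness theorem for time-independent coefficients does not extend to any H\"older class in the plane. The proof superposes solutions with complex frequencies in $t$ and rests on a method for steering many frequencies independently with a single real coefficient.
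\end{abstract}

\maketitle

\section{Introduction}

Let points of $\R^{1+n}$ be written as $(t,x)$, and let $A=A(x)$ be a real, symmetric, bounded and uniformly elliptic $n\times n$ matrix that does not depend on $t$. We study the elliptic equation
\begin{equation}\label{eq:ell}
\partial_t^2U+\Div_x(A\nabla_xU)=0
\end{equation}
along with the wave equation
\begin{equation}\label{eq:wave}
\partial_t^2U-\Div_x(A\nabla_xU)=0.
\end{equation}
For both, we ask whether a local solution that vanishes on one side of the hyperplane $\{x_1=0\}$ has to vanish near that hyperplane.

The answer is yes if $A$ has one derivative. Elliptic equations with Lipschitz coefficients have the unique continuation property in every dimension \cite{AKS,GL}. For waves, independence of $t$ is the key structural assumption. After work of Robbiano \cite{Robbiano} and H\"ormander \cite{Hormander}, Tataru \cite{Tataru} obtained uniqueness across all non-characteristic surfaces for time-independent $\rC^1$-coefficients, whereas a smooth time-dependent potential can destroy it \cite{AB}. Approximate controllability and the boundary control method in inverse problems \cite{Belishev} both rest on Tataru's theorem, see \cite{LL}.

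For rougher coefficients, the dimension matters. If $n=1$, then \eqref{eq:ell} is a planar equation and unique continuation holds for measurable $A$ by quasiconformal methods \cite{BN,AM}. Pli\'s \cite{Plis} and, in divergence form, Miller \cite{Miller} found counterexamples in three variables, and Mandache \cite{Mandache} and Filonov \cite{Filonov} did so in every H\"older class. Read as solutions that are constant in $t$, they dispose of \eqref{eq:ell} and \eqref{eq:wave} for all $n\ge3$.

This leaves $n=2$, that is, equations in $\R^3$ whose coefficients depend on two variables. Here there is no stationary counterexample, and eigenfunctions cannot vanish on an open set either \cite{Alessandrini}. Castro and Zuazua \cite{CZ} showed that H\"older densities can destroy observability estimates for waves, but their waves are only very small on the observation set. Recent positive results for rough coefficients need further structure, such as a scalar $\rC^{1/2}$-conductivity \cite{Liu} or a multiplier condition \cite{EIMO}. To our knowledge, the case $n=2$ has remained open for both equations. We answer it in the negative on the strip $\Omega\coloneqq\R\times(-1,1)$.

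\begin{theorem}\label{thm:main}
There is a real symmetric matrix $A$ on $\R^2$ with $\frac12\le A\le2$ and
\begin{equation}\label{eq:modulus}
|A(x)-A(x')|\le C|x-x'|\log^{15}\frac1{|x-x'|}\qquad(0<|x-x'|\le\tfrac12),
\end{equation}
such that each of the equations \eqref{eq:ell} and \eqref{eq:wave} has a real weak solution $U$ in $\R\times\Omega$ with
\[
U(t,x)=0\quad(t\in\R,\ x_1\ge0)\qquad\text{and}\qquad\supp U(0,\cdot)=\Omega\cap\{x_1\le0\}.
\]
\end{theorem}

In particular, $A\in\rC^\alpha$ for every $\alpha<1$. Thus, neither the dimension nor the regularity on the H\"older scale can be improved. The two solutions are the restrictions of one entire $\rH^1(\Omega)$-valued function of $t$ to the imaginary and the real axis.

We point out that the failure cannot be seen at any single frequency. For our coefficients, the planar equation $\Div_x(A\nabla_xu)=\lambda u$ does have the unique continuation property for every $\lambda\in\C$, see Remark~\ref{rem:single}.

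\subsection{Main ideas in the proof of Theorem~\ref{thm:main}}

Up to a change of variables, we work with the wave equation $\rho\,\partial_t^2U=L_aU$, where $L_a\coloneqq\partial_1a\partial_1+\partial_2^2$ and $a,\rho$ are scalar. We look for a solution
\[
U(t,x)=\sum_\lambda\cosh(t\sqrt\lambda)\,u_\lambda(x).
\]
Each $u_\lambda$ vanishes for $x_1\ge0$, so it can solve $(L_a-\lambda\rho)u_\lambda=0$ only approximately. The errors have to cancel in the sum.

The \textbf{first idea} is to pass errors on to higher frequencies. An error at frequencies $|\lambda|\le T^2/2$ can be re-expanded in $N$ non-real frequencies near the circle $|\lambda|=T^2$, up to a remainder that is exponentially small in $N$. This redundancy is familiar from the null series of Wolff \cite{Wolff} and Leont'ev \cite{Leontev}. For each new frequency we solve away the error and then extinguish the solution inside a thin layer, where we are still free to choose the coefficients. The layers accumulate at $\{x_1=0\}$, and the scheme converges if $N/T\to\infty$.

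For one frequency, such a layer can be built by the classical device of switching from one mode to the next \cite{Plis}. As in Meshkov's planar example \cite{Meshkov}, we alternate between nearly holomorphic and nearly antiholomorphic modes. This needs a finely tuned coefficient, and the main difficulty is that one real coefficient has to be tuned to $N\gg T$ frequencies at once.

The \textbf{second idea} resolves this difficulty. We add to $a$ and $\rho$ two tiny ripples of very different wavelengths. A mode $\e^{\mu x_2}$ then turns into a Floquet solution, whose Fourier coefficients are close to multiples of the monomials $\lambda^\alpha\mu^{2\beta}$. Tuning becomes polynomial interpolation in the \emph{two} variables $(\lambda,\mu^2)$. Its degree is little more than $\sqrt T$, so its cost is at most $\exp(T^{0.7})$. The errors to be corrected are of size $\exp(-T^{0.97})$, and a fixed point argument closes. Interpolation in $\lambda$ alone would need degree $N$, which is far too expensive.

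\subsection{Organization of the paper and further results}

Section~\ref{sec:notation} fixes the parameters. The second idea is carried out in Sections~\ref{sec:floquet} and~\ref{sec:control}. One layer is built in Sections~\ref{sec:quasi}--\ref{sec:layer}, and the layers are assembled in Section~\ref{sec:proof}. There we obtain the more precise Theorem~\ref{thm:general}, in which the spatial operator is smooth and only a scalar density is rough. A consequence for controllability is recorded in Section~\ref{sec:open}.

\section{Notation and parameters}\label{sec:notation}

\begin{itemize}
\item Points of the plane are $x=(s,y)$, so that $L_a=\partial_sa\partial_s+\partial_y^2$. We let $\T\coloneqq\R/2\pi\Z$, write $\fint$ for the average over $y\in\T$ and $\D$ for the unit disc. Square roots are principal ones.

\item Each layer is attached to an integer $j$. We put $T\coloneqq2^j$ and
\begin{align*}
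N&\coloneqq100jT,&\ell&\coloneqq j^{-2},&K&\coloneqq j^4T,&M&\coloneqq j^5T,\\
h&\coloneqq T^{-0.01},&\delta&\coloneqq j^{15}h,&Q&\coloneqq j^6hT,&G&\coloneqq\lceil T^{0.95}\rceil,\\
R&\coloneqq T^5,&\Lambda&\coloneqq T^5+1,&\Xi&\coloneqq T^{10},&\eps&\coloneqq T^{-j}.
\end{align*}

\item \emph{Every statement that involves these parameters is made for $j$ larger than an absolute constant.} The letter $C$ and the constants in $\lesssim$ and $O(\cdot)$ are absolute. We use freely that powers of $j$ are negligible against positive powers of $T$, and that $T^C\eps\to0$.

\item The set of frequencies is
\[
Z\coloneqq\Big\{\lambda\in\C:\lambda^{100}=\ii\Big(1+\frac k{jT}\Big)T^{200}\text{ for an integer }0\le k<jT\Big\}.
\]
It has $N$ elements and is disjoint from its complex conjugate $\overline Z$. Distinct points of $Z\cup\overline Z$ have distance at least $1$, and
\begin{equation}\label{eq:Z}
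T^2\le|\lambda|\le2T^2,\qquad|\im\lambda|\ge T^2/100\qquad(\lambda\in Z).
\end{equation}

\item To each $\lambda\in Z$ we assign an integer $\kappa_\lambda$ with $100T<\kappa_\lambda\le100T+\lceil\sqrt T\rceil$, using no value more than $N/\sqrt T+1$ times. We set $\kappa_{\bar\lambda}\coloneqq\kappa_\lambda$.

\item Finally, $\cM\coloneqq G\Z\cap[-2K,2K]$.
\end{itemize}

\section{Floquet solutions for two ripples}\label{sec:floquet}

The ripples from the introduction are
\[
a_0(y)\coloneqq1+2\eps\cos(\Xi y),\qquad q(y)\coloneqq2\eps\cos(\Lambda\Xi y).
\]
Given $\mu,\lambda\in\C$, we look for $E\in\C$ and $p(y)=\sum_{k\in\Z}b_k\e^{\ii k\Xi y}$ with $b_0=1$ and
\begin{equation}\label{eq:hill}
(\partial_y+\mu)^2p-\lambda qp=Ea_0p.
\end{equation}
As for the Mathieu equation \cite{AS}, the size of $b_k$ is governed by a shortest path from $0$ to $k$. We need this with a small relative error for very long paths, and we set up suitable weights first.

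\begin{definition}
Let $r\coloneqq\eps R^2/\Xi^2$. As $\Lambda$ is odd, each $k\in\Z$ can uniquely be written as $k=\alpha\Lambda+\beta$ with integers $\alpha,\beta$ and $|\beta|<\Lambda/2$. We put
\[
|k|_*\coloneqq|\alpha|+|\beta|,\qquad W_k\coloneqq\frac{r^{|k|_*}}{\Lambda^{2|\alpha|}\,(|\alpha|!)^2\,(|\beta|!)^2}.
\]
The \textbf{neighbors} of $k$ are $k\pm1$ and $k\pm\Lambda$. The \textbf{parent} of $k\ne0$ is $k-\Lambda\sgn\alpha$ if $\alpha\neq0$, and $k-\sgn\beta$ if $\alpha=0$.
\end{definition}

For $n\ge1$, there are at most $4n$ integers with $|k|_*=n$.

\begin{lemma}\label{lem:weights}
Let $k'$ be a neighbor of $k\ne0$ and let $\vartheta\coloneqq rW_{k'}/(k^2W_k)$.
\begin{enumerate}
\item Either $|k'|_*=|k|_*+1$ and $\vartheta\le r^2$, or $|k'|_*=|k|_*-1$ and $\vartheta\le4$.
\item Let $|k|_*\le T$. Then $\vartheta=1+O(T^{-4})$ if $k'$ is the parent of $k$, and $\vartheta=O(T^{-8})$ otherwise.
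\end{enumerate}
\end{lemma}

\begin{proof}
Passing to $k'$ changes exactly one of the numbers $|\alpha|$, $|\beta|$, and it does so by one. This remains true when a step $\pm1$ leaves the range $|\beta|<\Lambda/2$, because then $\beta$ changes sign and $\alpha$ moves by one. In case of an increase, $W_{k'}\le rW_k$. If $|\alpha|$ decreases, then $\vartheta=\alpha^2\Lambda^2/k^2$, and if $|\beta|$ decreases, then $\vartheta=\beta^2/k^2$. Now (i) follows from $|k|\ge\max(|\beta|,|\alpha|\Lambda/2)$. For (ii), we use that $k=\beta$ if $\alpha=0$, and $k=\alpha\Lambda(1+O(T^{-4}))$ otherwise.
\end{proof}

\begin{lemma}\label{lem:floquet}
For $|\mu|<R+M$ and $|\lambda|<R^2$ there is a solution $E(\mu,\lambda)$, $p(\mu,\lambda;\cdot)$ to \eqref{eq:hill} that is holomorphic in $(\mu,\lambda)$ and has the following properties.
\begin{enumerate}
\item $|E-\mu^2|\le1$ and $|b_k|\le(100r)^{|k|_*}$. In particular, $\|p-1\|_{\rC^4}\le T^C\eps$.
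\item If $|k|_*\le T$, then $|b_k|\le2W_k$ and
\[
\frac{b_k}{W_k}=\Big(-\frac\lambda{R^2}\Big)^{|\alpha|}\Big(-\frac{\mu^2}{R^2}\Big)^{|\beta|}+O(T^{-3}).
\]
\item $E(-\mu,\lambda)=E(\mu,\lambda)$ and $\overline{p(\mu,\lambda;y)}=p(\bar\mu,\bar\lambda;y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In terms of Fourier coefficients, \eqref{eq:hill} reads
\begin{equation}\label{eq:rec}
\begin{split}
E&=\mu^2-\eps E(b_1+b_{-1})-\eps\lambda(b_\Lambda+b_{-\Lambda}),\\
b_k&=\frac r{k^2}\Big(z_k(b_{k-1}+b_{k+1})+z_k'(b_{k-\Lambda}+b_{k+\Lambda})\Big)\qquad(k\neq0),
\end{split}
\end{equation}
where, as long as $|E-\mu^2|\le1$,
\[
(z_k,z_k')\coloneqq\frac{k^2\Xi^2}{(\mu+\ii k\Xi)^2-E}\cdot\frac{(E,\lambda)}{R^2}=-\frac{(\mu^2,\lambda)}{R^2}+O(T^{-5}).
\]
In particular, $|z_k|,|z_k'|\le1+O(M/R)$, and $M/R=j^5T^{-4}$.

Let $\Gamma_n\coloneqq(1+T^{-3})^n$ for $n\le T$ and $\Gamma_n\coloneqq100\,\Gamma_{n-1}$ for $n>T$. Consider the closed subset of $\C\times\ell^1(\Z)$ given by
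\[
|E-\mu^2|\le1,\qquad b_0=1,\qquad|b_k|\le\Gamma_{|k|_*}W_k.
\]
The right-hand sides of \eqref{eq:rec} map this set into itself. This is clear for $E$. By Lemma~\ref{lem:weights}, the new value of $|b_k|/(\Gamma_{|k|_*}W_k)$ is at most
\[
\big(1+O(M/R)\big)\Big(\frac{1+O(T^{-4})}{1+T^{-3}}+O(T^{-8})\Big)\le1
\]
if $|k|_*\le T$, and at most $8\max(\frac4{100},100r^2)\le1$ otherwise. The Lipschitz constant of the map is $O(\eps R^2)$. Hence, it has a unique fixed point, which is holomorphic as a uniform limit of holomorphic iterates. This proves (i) and the first claim in (ii).

Let $1\le|k|_*\le T$ and let $k'$ be the parent of $k$. By \eqref{eq:rec} and Lemma~\ref{lem:weights}~(ii),
\[
b_k/W_k=z\,b_{k'}/W_{k'}+O(T^{-4}),
\]
with $z=-\lambda/R^2$ if $\alpha\ne0$ and $z=-\mu^2/R^2$ if $\alpha=0$. Since $|z|^T\le2$, at most $T$ iterations give (ii).

Multiplying \eqref{eq:hill} by $p(-\mu,\lambda;\cdot)$ and integrating by parts, we get
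\[
\big(E(\mu,\lambda)-E(-\mu,\lambda)\big)\fint a_0\,p(\mu,\lambda;\cdot)\,p(-\mu,\lambda;\cdot)=0,
\]
and the average is close to $1$. The second identity in (iii) follows from uniqueness of the fixed point.
\end{proof}

We turn to products of two Floquet solutions. Given an integer $|\eta|\le2M$, the function
\[
\Psi_\eta\coloneqq p(\nu-\tfrac{\ii\eta}2,\lambda;\cdot)\;p(-\nu-\tfrac{\ii\eta}2,\lambda;\cdot)\qquad(|\nu|<R,\ |\lambda|<R^2)
\]
is even in $\nu$. We can therefore regard it as a holomorphic function of
\[
\zeta=(\zeta_1,\zeta_2)\coloneqq(-\lambda/R^2,-\nu^2/R^2)\in\D^2.
\]

\begin{lemma}\label{lem:product}
Let $d\coloneqq\lfloor T^{0.6}\rfloor$ and let $\alpha,\beta\ge0$ be integers with $\alpha+\beta\le d$. There is a number $S_{\alpha\beta}\ge r^{2d}$ such that
\[
\Phi_{\alpha\beta}(\zeta)\coloneqq\frac1{S_{\alpha\beta}}\fint\Psi_\eta\,\e^{-\ii(\alpha\Lambda+\beta)\Xi y}=\zeta_1^\alpha\zeta_2^\beta+O(T^{-3})\qquad(\zeta\in\D^2).
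\]
\end{lemma}

\begin{proof}
Let $k\coloneqq\alpha\Lambda+\beta$. The average equals $\sum_{k'}b^+_{k'}b^-_{k-k'}$, where $b^\pm$ are the coefficients of the two factors. We call $k'=\alpha'\Lambda+\beta'$ principal if $0\le\alpha'\le\alpha$ and $0\le\beta'\le\beta$, and let $S=S_{\alpha\beta}$ be the sum of $W_{k'}W_{k-k'}$ over all principal $k'$. Then $S\ge W_k\ge(r\Lambda^{-2}d^{-2})^d\ge r^{2d}$.

We have $-(\pm\nu-\ii\eta/2)^2/R^2=\zeta_2+O(M/R)$ and $dM/R\le T^{-3}$. Thus, by Lemma~\ref{lem:floquet}~(ii), the principal terms sum up to $S(\zeta_1^\alpha\zeta_2^\beta+O(T^{-3}))$.

Next, let $k'$ be non-principal with $|k'|_*\le T/2$. Then $k-k'$ has the digits $\alpha-\alpha'$ and $\beta-\beta'$, and $|k-k'|_*\le T$. Each step that moves $(\alpha',\beta')$ towards the principal rectangle increases $W_{k'}W_{k-k'}$ by a factor of at least $r^{-2}$. Hence, $|b^+_{k'}b^-_{k-k'}|\le4r^2S$, and there are at most $T^2$ such terms. The remaining terms contribute at most $\sum_{n>T/2}4n(100r)^n\le r^{T/4}\le rS$.
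\end{proof}

\section{From one coefficient to many frequencies}\label{sec:control}

For $\lambda\in Z\cup\overline Z$ and integers $|m|\le M$, we introduce the functions
\[
Y_{\lambda,m}\coloneqq\e^{\ii my}p(\kappa_\lambda+\ii m,\lambda;y),\qquad Y^\flat_{\lambda,m}\coloneqq\e^{-\ii my}p(-\kappa_\lambda-\ii m,\lambda;y)
\]
and the operator $H_\lambda\coloneqq a_0^{-1}((\partial_y+\kappa_\lambda)^2-\lambda q)$ on $\T$. With $E_{\lambda,m}\coloneqq E(\kappa_\lambda+\ii m,\lambda)$, Lemma~\ref{lem:floquet} gives
\begin{equation}\label{eq:eigen}
H_\lambda Y_{\lambda,m}=E_{\lambda,m}Y_{\lambda,m},\qquad\fint a_0(H_\lambda g)Y^\flat_{\lambda,m}=E_{\lambda,m}\fint a_0\,g\,Y^\flat_{\lambda,m}
\end{equation}
for all $g\in\rH^2(\T)$. The following result is the heart of the construction. It says that one real function can be given arbitrary matrix coefficients for all $\lambda\in Z$ at once, at a cost that is subexponential in $T$.

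\begin{proposition}\label{prop:control}
Let complex numbers $B(\lambda,m,m')$ be given for $\lambda\in Z$, $m\in\cM$ and integers $|m'|\le M$. There is a real trigonometric polynomial $c$ of degree at most $T^{16}$, depending $\R$-linearly on $B$, such that $\|c\|_{\rC^2}\le\exp(T^{0.7})\max|B|$ and
\[
\fint c\,Y_{\lambda,m}Y^\flat_{\lambda,m'}=B(\lambda,m,m')\qquad\text{for all these }\lambda,m,m'.
\]
\end{proposition}

We reduce this to an interpolation problem. Fix an integer $|\eta|\le2M$. For $\lambda\in Z\cup\overline Z$ and $m\in\cM$, let $\zeta(\lambda,m)$ be the point of $\D^2$ that corresponds to $\lambda$ and $\nu=\kappa_\lambda+\ii m+\ii\eta/2$. Since $\re\nu>0$, these points are distinct. They form a set $X_\eta\subseteq(\frac12\D)^2$.

\begin{lemma}\label{lem:interpolation}
For each $f\colon X_\eta\to\C$ there are coefficients $(\gamma_{\alpha\beta})_{\alpha+\beta\le d}$, depending linearly on $f$, such that $\sum\gamma_{\alpha\beta}\Phi_{\alpha\beta}=f$ on $X_\eta$ and $\sum|\gamma_{\alpha\beta}|\le\exp(T^{0.58})\max|f|$.
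\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:control}, assuming Lemma~\ref{lem:interpolation}]
Extend $B$ by zero to $\lambda\in\overline Z$ and to $|m'|>M$. For each $|\eta|\le2M$, apply the lemma to $f(\zeta(\lambda,m))\coloneqq B(\lambda,m,m+\eta)$ and set
\[
c_\eta\coloneqq\sum_{\alpha+\beta\le d}\frac{\gamma_{\alpha\beta}}{S_{\alpha\beta}}\,\e^{-\ii(\alpha\Lambda+\beta)\Xi y},\qquad\tilde c\coloneqq\sum_{|\eta|\le2M}\e^{\ii\eta y}c_\eta.
\]
Let $\lambda\in Z\cup\overline Z$, $m\in\cM$ and $|m'|\le M$. All frequencies of $\e^{\ii\eta y}c_\eta Y_{\lambda,m}Y^\flat_{\lambda,m'}$ lie in $\eta+m-m'+\Xi\Z$. As $4M<\Xi$, the average of this function vanishes unless $\eta=m'-m$. In that case the function is $c_\eta\Psi_\eta$, with $\Psi_\eta$ taken at $\zeta(\lambda,m)$. Therefore,
\[
\fint\tilde c\,Y_{\lambda,m}Y^\flat_{\lambda,m'}=B(\lambda,m,m').
\]
For $\lambda\in Z$, Lemma~\ref{lem:floquet}~(iii) now shows that
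\[
\fint\overline{\tilde c}\;Y_{\lambda,m}Y^\flat_{\lambda,m'}=\overline{B(\bar\lambda,-m,-m')}=0.
\]
Hence, $c\coloneqq2\re\tilde c$ has the prescribed averages. Its degree is at most $d\Lambda\Xi+2M\le T^{16}$, and the norm bound follows from $S_{\alpha\beta}^{-1}\le r^{-2d}\le\exp(T^{0.65})$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:interpolation}]
We measure polynomials by the $\ell^1$-norm of their coefficients.

\textbf{Step 1: Lagrange polynomials of low degree.} The second coordinate of $\zeta(\lambda,m)$ is in one-to-one correspondence with $(\kappa_\lambda,m)$. Thus, it takes at most $\lceil\sqrt T\rceil(4K/G+1)\le T^{0.56}$ values, and each value is shared by at most $2(N/\sqrt T+1)\le T^{0.56}$ points. Distinct values of either coordinate differ by at least $R^{-2}$. For $\xi\in X_\eta$, let
\[
\pi_\xi(\zeta)\coloneqq\prod_z\frac{\zeta_2-z}{\xi_2-z}\ \prod_{\xi'}\frac{\zeta_1-\xi_1'}{\xi_1-\xi_1'},
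\]
where $z$ runs through the other values of the second coordinate and $\xi'$ through the other points with $\xi_2'=\xi_2$. Then $\pi_\xi$ equals $1$ at $\xi$ and vanishes on the rest of $X_\eta$. Its degree is at most $2T^{0.56}\le d$ and its norm is at most $(2R^2)^{2T^{0.56}}\le\exp(T^{0.57})$.

\textbf{Step 2: Matching Taylor polynomials.} On polynomials of degree at most $d$, consider the linear map that sends $\zeta_1^\alpha\zeta_2^\beta$ to the Taylor polynomial of degree $d$ of $\Phi_{\alpha\beta}$ at the origin. By Lemma~\ref{lem:product} and Cauchy's estimates, it differs from the identity by $O(d^2T^{-3})\le\frac12$ in norm. So, there is a linear combination $\Phi^\xi$ of the $\Phi_{\alpha\beta}$, with coefficients of $\ell^1$-norm at most $2\exp(T^{0.57})$, whose Taylor polynomial is $\pi_\xi$.

\textbf{Step 3: Conclusion.} The function $\Phi^\xi-\pi_\xi$ is bounded by $5\exp(T^{0.57})$ on $\D^2$ and vanishes to order $d+1$ at the origin. The Schwarz lemma on complex lines gives
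\[
|\Phi^\xi-\pi_\xi|\le5\exp(T^{0.57})\,2^{-d}\le T^{-3}\qquad\text{on }X_\eta.
\]
Since $X_\eta$ has at most $T^2$ points, the matrix $(\Phi^\xi(\xi'))_{\xi',\xi}$ has an inverse of norm at most $2$ on $\ell^\infty(X_\eta)$. The claim follows.
\end{proof}

\section{Localized quasimodes}\label{sec:quasi}

The rough part of the density is $\rho_0(s)\coloneqq1+\delta\sin(s/h)$. On the cylinder $\R\times\T$ we consider
\[
P_\lambda\coloneqq\partial_s^2-\lambda\rho_0(s)+H_\lambda\qquad(\lambda\in Z).
\]
In this section we construct approximate solutions to $P_\lambda v=0$ that decay like a narrow Gaussian in $s$.

\begin{proposition}\label{prop:quasi}
For each $\lambda\in Z$ there are a weight $\omega_\lambda\colon\R\to(0,\infty)$ and a smooth function $v_\lambda^0=\sum_{m\in\cM}g_{\lambda,m}(s)Y_{\lambda,m}(y)$ with the following properties.
\begin{enumerate}
\item $\log\omega_\lambda$ is $2K$-Lipschitz, $\omega_\lambda(0)=1$, and $\log\omega_\lambda(s)\le T-j^6Ts^2/7$ for $|s|\le\ell$.
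\item $\sum_m|g_{\lambda,m}|^2\ge\omega_\lambda^2$ and $|\partial_s^kg_{\lambda,m}|\le T^C\omega_\lambda$ for $k\le2$.
\item $|v_\lambda^0|\ge\omega_\lambda/2$ for $|s|\le h/2$.
\item $|\partial^\gamma P_\lambda v_\lambda^0|\le\exp(-T^{0.97})\,\omega_\lambda$ for $|\gamma|\le2$.
\end{enumerate}
\end{proposition}

We fix $\lambda$ and drop it from the notation. For real $m$, let $\mu_m\coloneqq\kappa+\ii m$ and $\theta(m)\coloneqq\mu_m(1-\lambda/\mu_m^2)^{1/2}$. From $\kappa\ge100T$ and \eqref{eq:Z} we get
\begin{equation}\label{eq:theta}
|\theta(m)-\mu_m|\le T/50,\qquad|\theta'(m)|\le2.
\end{equation}

\subsection{A single mode}

By \eqref{eq:eigen}, a function $\psi(s)$ with $\psi'=\sigma\psi$ satisfies
\begin{equation}\label{eq:riccati}
P(\psi Y_m)=(\sigma'+\sigma^2-\lambda\rho_0+E_m)\,\psi Y_m.
\end{equation}
We make the bracket small by the WKB method, compare with \cite{Davies}. Analyticity of $\rho_0$ yields exponential accuracy.

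\begin{lemma}\label{lem:wkb}
Let $m\in\cM$, $\theta\coloneqq\theta(m)$ and $\varsigma\in\{\pm1\}$. There is a smooth function $\sigma\colon\R\to\C$ with $\|\sigma\|_{\rC^2}\le T^C$ and $\|\sigma'+\sigma^2-\lambda\rho_0+E_m\|_{\rC^2}\le\exp(-T^{0.98})$, such that
\[
\sigma(s)=\varsigma\ii\Big(\theta-\frac{\lambda\delta\sin(s/h)}{2\theta}\Big)+O(T^{0.985}).
\]
\end{lemma}

\begin{proof}
Let $\Sigma_k\coloneqq\{s\in\C:|\im s|<h-k/T\}$ and $V(s)\coloneqq E_m-\mu_m^2-\lambda\delta\sin(s/h)$. We have $|V|\le5\delta T^2$ on $\Sigma_0$ and $|\theta|\ge99T$. Define
\[
\tau_0\coloneqq\varsigma\ii\theta,\qquad\tau_{k+1}\coloneqq\varsigma\ii\theta\Big(1+\frac{\tau_k'+V}{\theta^2}\Big)^{1/2}.
\]
We claim that $\tau_{k+1}$ is holomorphic on $\Sigma_k$ with $|\tau_{k+1}-\tau_k|\le2^{-k}\delta T$. Since $z\mapsto(1+z)^{1/2}$ is $1$-Lipschitz for $|z|\le\frac12$, this holds for $k=0$. If it holds up to $k$, then Cauchy's estimates give
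\[
|\tau_{k+1}'-\tau_k'|\le2^{-k}\delta T^2\quad\text{and}\quad|\tau_{k+1}'|\le2\delta T^2\qquad\text{on }\Sigma_{k+1}.
\]
Thus, $\tau_{k+2}$ is defined on $\Sigma_{k+1}$ and $|\tau_{k+2}-\tau_{k+1}|\le2^{-k}\delta T^2/|\theta|$, which proves the claim.

Take $k\coloneqq\lfloor hT/2\rfloor-1$ and $\sigma\coloneqq\tau_{k+1}$. Then $\sigma'+\sigma^2-\lambda\rho_0+E_m=\tau_{k+1}'-\tau_k'$ is bounded by $2^{-k}T^2$ for $|\im s|<h/2$. As $hT=T^{0.99}$, both $\rC^2$-bounds follow from Cauchy's estimates. These also give $|\tau_k'|\le4\delta T/h$ on $\R$. Expanding the square root, we obtain the formula for $\sigma$ with an error $O(\delta/h+\delta^2T)=O(T^{0.985})$.
\end{proof}

\subsection{Switching between modes}

We line up modes with mean growth rates $-nQ$ and alternating signs $\varsigma$. The oscillation of $\rho_0$ pushes the rates of consecutive modes in different ways. This lets each mode overtake its predecessor for a while, although it decays faster on average.

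\begin{proof}[Proof of Proposition~\ref{prop:quasi}]
\textbf{Step 1: The modes.} Let $J\coloneqq\lfloor\ell/h\rfloor$, so that $JQ\le K$. For $|n|\le J$, put $\varsigma_n\coloneqq(-1)^{n+1}\sgn(\im\lambda)$. By \eqref{eq:theta} and the intermediate value theorem, we can pick $m_n\in\cM$ such that $\theta_n\coloneqq\theta(m_n)$ satisfies
\[
|\im\theta_n-\varsigma_nnQ|\le G.
\]
Note that $Q=j^6T^{0.99}$ is much larger than $G$ and $T^{0.985}$. In particular, $m_{n+1}\ne m_n$. Let $\sigma_n$ be given by Lemma~\ref{lem:wkb} for $m_n$ and $\varsigma_n$. Then
\begin{equation}\label{eq:rate}
\re\sigma_n(s)=-nQ+\varsigma_n\frac\delta2\sin(s/h)\im\frac\lambda{\theta_n}+O(T^{0.985}).
\end{equation}

\textbf{Step 2: Overtaking.} Let $s_n\coloneqq(n+\frac12)\pi h$ for $-J\le n<J$. We claim that
\begin{equation}\label{eq:overtake}
\re(\sigma_{n+1}-\sigma_n)(s)\ge Q\qquad(|s-s_n|\le h).
\end{equation}
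The number $z\coloneqq\theta_{n+1}-\overline{\theta_n}$ satisfies $|\re z|\le T/25$ and $|\im z|\le2Q$, so $|z|\le T/20$. We write
\[
\frac1{\theta_n}+\frac1{\theta_{n+1}}=\frac1{|\theta_n|^2}\Big(2\re\theta_n-\frac{z\theta_n}{\theta_{n+1}}\Big).
\]
Here $\re\theta_n\ge99T$, $|z\theta_n/\theta_{n+1}|\le T/10$ and $|\theta_n|\le2K$. Together with \eqref{eq:Z}, this leads to
\[
\sgn(\im\lambda)\im\Big(\frac\lambda{\theta_n}+\frac\lambda{\theta_{n+1}}\Big)\ge\frac{1.98\,T^3-0.2\,T^3}{|\theta_n|^2}\ge\frac{T^3}{4K^2}.
\]
For $|s-s_n|\le h$ we have $(-1)^n\sin(s/h)\ge\cos1>\frac12$. Hence, \eqref{eq:rate} gives
\[
\re(\sigma_{n+1}-\sigma_n)(s)\ge\frac{\delta T^3}{16K^2}-2Q=\Big(\frac j{16}-2\Big)Q,
\]
and \eqref{eq:overtake} follows.

\textbf{Step 3: Gluing.} Let $\psi_n'=\sigma_n\psi_n$, normalized by $\psi_0(0)=1$ and $\psi_{n+1}(s_n)=\psi_n(s_n)$. The points $s_n$ cut $\R$ into closed intervals $I_{-J},\dots,I_J$, where $I_n=[s_{n-1},s_n]$ for $|n|<J$ and the outer two are half-lines. We define $\omega\coloneqq|\psi_n|$ on $I_n$. Let $\chi_n$ be a smooth cut-off that equals $1$ within distance $h/2$ of $I_n$, is supported within distance $h$ of $I_n$, and satisfies $\|\chi_n\|_{\rC^4}\lesssim h^{-4}$. We put
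\[
v^0\coloneqq\sum_{|n|\le J}\chi_n\psi_nY_{m_n},\qquad\text{that is,}\qquad g_m\coloneqq\sum_{n:\,m_n=m}\chi_n\psi_n.
\]
Integrating \eqref{eq:overtake} from the endpoints of $I_n$, we find
\begin{equation}\label{eq:dominated}
|\psi_n|\le\omega\ \text{ on }\supp\chi_n,\qquad|\psi_n|\le\e^{-Qh/2}\omega\ \text{ on }\supp\chi_n'.
\end{equation}

\textbf{Step 4: Verification.} By \eqref{eq:rate}, $|\re\sigma_n|\le2K$. The outer intervals do not meet $[-\ell,\ell]$, so that $(\log\omega)'(s)=-Qs/(\pi h)+O(\delta T)$ almost everywhere in $[-\ell,\ell]$. Since $Q/h=j^6T$, we obtain (i).

At any $s$, at most two cut-offs are non-zero. Their indices are consecutive, so the corresponding $m_n$ are distinct. Thus, $|g_{m_n}|=\omega$ on $I_n$, and (ii) follows from \eqref{eq:dominated}. For $|s|\le h/2$ we have $v^0=\psi_0Y_{m_0}$, which gives (iii). Finally, \eqref{eq:riccati} yields
\[
Pv^0=\sum_n\Big(\chi_n(\sigma_n'+\sigma_n^2-\lambda\rho_0+E_{m_n})+2\chi_n'\sigma_n+\chi_n''\Big)\psi_nY_{m_n}.
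\]
Now (iv) follows from Lemma~\ref{lem:wkb}, \eqref{eq:dominated} and $Qh=j^6T^{0.98}$.
\end{proof}

\section{From quasimodes to exact solutions}\label{sec:exact}

We correct all $N$ quasimodes by one common real perturbation of the density. From now on, $\varphi\in\rC_c^\infty(-2,2)$ is a fixed function with $0\le\varphi\le1$ and $\varphi=1$ on $[-1,1]$.

\begin{definition}
Let $X_\lambda^n$ be the Sobolev space on $\R\times\T$ with norm
\[
\|w\|_{X_\lambda^n}\coloneqq\sum_{|\gamma|\le n}M^{-|\gamma|}\|\omega_\lambda^{-1}\partial^\gamma w\|_{\rL^2(\R\times\T)}.
\]
Let $\cC$ be the closed subspace of real functions in $\rH^2(\R\times\T)$ that are trigonometric polynomials of degree at most $T^{16}$ in $y$.
\end{definition}

For $c\in\cC$ and $w\in X_\lambda^2$ we have
\begin{equation}\label{eq:embed}
\begin{gathered}
\|c\|_{\rC^1}+\|\partial_y^2c\|_\infty\le T^C\|c\|_{\rH^2},\qquad\|\omega_\lambda^{-1}w\|_\infty\le T^C\|w\|_{X_\lambda^2},\\
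\|cw\|_{X_\lambda^2}\le T^C\|c\|_{\rH^2}\|w\|_{X_\lambda^2}.
\end{gathered}
\end{equation}
The first bound is the Sobolev embedding on $\R$ for each Fourier coefficient. The second one is the Sobolev embedding on squares of side $1/K$, where $\omega_\lambda$ is comparable to a constant. The third one then follows from the product rule.

\subsection{The linear problem}

On high modes, $P_\lambda$ is invertible.

\begin{lemma}\label{lem:high}
Let $F\in X_\lambda^2$ satisfy $\fint a_0F(s,\cdot)Y^\flat_{\lambda,m}=0$ for all $s\in\R$ and $|m|\le M$. Then $P_\lambda w=F$ has a solution that depends linearly on $F$ and satisfies $\|w\|_{X_\lambda^2}\le\|F\|_{X_\lambda^2}$.
\end{lemma}

\begin{proof}
Let $\Pi_0$ be the Fourier projection in $y$ onto the modes $|m|\le M$, and let
\[
\Pi g\coloneqq\sum_{|m|\le M}\Big(\fint a_0\,g\,Y^\flat_{\lambda,m}\Big)Y_{\lambda,m}.
\]
By \eqref{eq:eigen}, $\Pi$ commutes with $P_\lambda$. By Lemma~\ref{lem:floquet}~(i), $\Pi-\Pi_0$ has norm at most $T^C\eps$ on $X_\lambda^2$ and on $X_\lambda^4$.

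The operator $P^0\coloneqq\partial_s^2+\partial_y^2-M^2\Pi_0$ acts on the $m$-th Fourier mode as $\partial_s^2-\nu_m^2$, where $\max(|m|,M)\le\nu_m\le2\max(|m|,M)$. Since $\log\omega_\lambda$ is $2K$-Lipschitz and $2K\le\nu_m/2$, no non-trivial combination of $\e^{\pm\nu_ms}$ lies in $\rL^2(\omega_\lambda^{-2}\mathrm ds)$. By Young's inequality, the convolutions with the fundamental solution $-\e^{-\nu_m|s|}/(2\nu_m)$ and with its derivative have norms at most $2\nu_m^{-2}$ and $2\nu_m^{-1}$ on this space. They commute with $\partial_s$, and second derivatives are controlled through the equation. By Plancherel's theorem, $P^0\colon X_\lambda^4\to X_\lambda^2$ has an inverse of norm $O(M^{-2})$.

Up to an operator of norm at most $T^C\eps$, the difference $P_\lambda-M^2\Pi-P^0$ equals $2\kappa_\lambda\partial_y+\kappa_\lambda^2-\lambda\rho_0$. Its norm from $X_\lambda^4$ to $X_\lambda^2$ is therefore $O(TM)=O(j^{-5}M^2)$. Consequently, $P_\lambda-M^2\Pi$ has an inverse of norm $O(M^{-2})$, too. Let $w\coloneqq(P_\lambda-M^2\Pi)^{-1}F$. Then $(P_\lambda-M^2\Pi)\Pi w=\Pi F=0$. Hence, $\Pi w=0$ and $P_\lambda w=F$.
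\end{proof}

The low modes are removed by Proposition~\ref{prop:control}, separately for each $s$.

\begin{lemma}\label{lem:linear}
There is an $\R$-linear map that assigns to each family $F_\lambda\in X_\lambda^2$, $\lambda\in Z$, functions $c\in\cC$ and $w_\lambda\in X_\lambda^2$ such that
\[
P_\lambda w_\lambda=F_\lambda+\lambda a_0^{-1}c\,v_\lambda^0\qquad(\lambda\in Z)
\]
and $\|c\|_{\rH^2}+\max_\lambda\|w_\lambda\|_{X_\lambda^2}\le\exp(T^{0.8})\max_\lambda\|F_\lambda\|_{X_\lambda^2}$.
\end{lemma}

\begin{proof}
Let $c(s,\cdot)$ be given by Proposition~\ref{prop:control} for the data
\[
B_s(\lambda,m,m')\coloneqq-\frac{\overline{g_{\lambda,m}(s)}}{\lambda\sum_{k\in\cM}|g_{\lambda,k}(s)|^2}\fint a_0F_\lambda(s,\cdot)Y^\flat_{\lambda,m'}.
\]
By Proposition~\ref{prop:quasi}~(ii), the fraction and its first two derivatives are bounded by $T^C\omega_\lambda^{-1}$. So, each of these at most $T^C$ functions of $s$ has norm at most $T^C\|F_\lambda\|_{X_\lambda^2}$ in $\rH^2(\R)$. Since the map $B\mapsto c$ is linear and does not depend on $s$, we get
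\[
\|c\|_{\rH^2}\le T^C\exp(T^{0.7})\max_\lambda\|F_\lambda\|_{X_\lambda^2}.
\]
For $|m'|\le M$, we have by construction
\[
\fint\lambda c\,v_\lambda^0\,Y^\flat_{\lambda,m'}=\lambda\sum_{m\in\cM}g_{\lambda,m}(s)B_s(\lambda,m,m')=-\fint a_0F_\lambda Y^\flat_{\lambda,m'}.
\]
Thus, Lemma~\ref{lem:high} applies to $F_\lambda+\lambda a_0^{-1}cv_\lambda^0$. It remains to note that $\|cv_\lambda^0\|_{X_\lambda^2}\le T^C\|c\|_{\rH^2}$, again by Proposition~\ref{prop:quasi}~(ii).
\end{proof}

\subsection{The non-linear problem}

We allow for small sources that depend on the perturbation. Let $\cB$ be the closed ball in $\cC$ with center $0$ and radius $\exp(-T^{0.9})$.

\begin{proposition}\label{prop:exact}
For $\lambda\in Z$, let $F_\lambda\colon\cB\to X_\lambda^2$ be bounded by $\e^{-T}$ and Lipschitz with constant $\e^{-T}$. Then there are $c\in\cB$ and functions $v_\lambda$ with $\|v_\lambda-v_\lambda^0\|_{X_\lambda^2}\le\exp(-T^{0.9})$ such that
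\[
P_\lambda v_\lambda-\lambda a_0^{-1}c\,v_\lambda=F_\lambda(c)\qquad(|s|<1,\ \lambda\in Z).
\]
\end{proposition}

\begin{proof}
Given $c\in\cB$ and $w_\lambda$ with $\|w_\lambda\|_{X_\lambda^2}\le\exp(-T^{0.9})$, we apply Lemma~\ref{lem:linear} to the family
\[
F_\lambda(c)-\varphi(s)P_\lambda v_\lambda^0+\lambda a_0^{-1}c\,w_\lambda.
\]
By Proposition~\ref{prop:quasi}~(iv) and \eqref{eq:embed}, this family has norm at most $T^C\exp(-2T^{0.9})$ and depends on $(c,(w_\lambda))$ with Lipschitz constant at most $T^C\exp(-T^{0.9})$. Even after multiplication by $\exp(T^{0.8})$, these bounds show that we have defined a contraction of the product of balls into itself. At its fixed point we put $v_\lambda\coloneqq v_\lambda^0+w_\lambda$.
\end{proof}

\section{Screening by a thin layer}\label{sec:layer}

We return to the plane. The next result says that $N$ arbitrary sources, one for each frequency, can be screened off by modifying the coefficients in the layer $\{|s|<\ell\}$.

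\begin{proposition}\label{prop:layer}
Let $a,\rho\colon\R^2\to[\frac12,2]$ be measurable and equal to $1$ for $s>-\ell$. For $\lambda\in Z$, let $f_\lambda\in\rL^2(\Omega)$ vanish for $s>-\ell$ and have norm at most $1$. Put $\tilde a\coloneqq a+\varphi(2s/\ell)(a_0-1)$. There is a real function $\varrho\in\rC^1(\R^2)$, supported in $\{|s|<\ell\}$, with
\begin{equation}\label{eq:varrho}
|\varrho|\le2\delta,\qquad|\partial_s\varrho|\le2j^{15},\qquad|\partial_y\varrho|+|\partial_y^2\varrho|\le1,
\end{equation}
and there are $u_\lambda\in\rH^1(\Omega)$ that vanish for $s\ge\ell/2$, such that for all $\lambda\in Z$:
\begin{enumerate}
\item $(L_{\tilde a}-\lambda(\rho+\varrho))u_\lambda=f_\lambda+\tilde f_\lambda$ in $\Omega$, where $\|\tilde f_\lambda\|_{\rL^2(\Omega)}\le\e^{-N}$.
\item $\|u_\lambda\|_{\rH^1(\Omega)}\le\e^{500T}$.
\item If $f_\lambda=0$, then $\|u_\lambda\|_{\rL^2(\Omega)}\ge1$.
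\end{enumerate}
\end{proposition}

\begin{proof}
For $c\in\cB$, viewed as a periodic function of $y$, let
\[
\varrho_c\coloneqq\varphi(2s/\ell)(a_0\rho_0+q+c-1),\qquad L_{\lambda,c}\coloneqq L_{\tilde a}-\lambda(\rho+\varrho_c).
\]
Each $\varrho_c$ satisfies \eqref{eq:varrho} in view of \eqref{eq:embed}. The definitions are made such that
\begin{equation}\label{eq:conjugate}
L_{\lambda,c}(\e^{\kappa_\lambda y}v)=\e^{\kappa_\lambda y}a_0\big(P_\lambda v-\lambda a_0^{-1}c\,v\big)\qquad(|s|<\ell/2).
\end{equation}

\textbf{Step 1: Solving in the whole plane.} The operator $(\rho+\varrho_c)^{-1}L_{\tilde a}$ is self-adjoint in $\rL^2((\rho+\varrho_c)\mathrm dx)$ and $\lambda$ is not real. Hence, $L_{\lambda,c}z=f$ has a unique solution $z\in\rH^1(\R^2)$ for every $f\in\rL^2(\R^2)$. We test the equation with $\bar z$ and use \eqref{eq:Z}. The imaginary part gives $\|z\|_2\lesssim T^{-2}\|f\|_2$, and then the real part gives $\|\nabla z\|_2\lesssim T^{-1}\|f\|_2$. In particular, $\|z\|_{\rH^1}\le\|f\|_2$.

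On $O\coloneqq(-\frac\ell2,\frac\ell2)\times(-3,3)$ the equation reads $a_0\partial_s^2z+\partial_y^2z=f+\lambda(1+\varrho_c)z$, and $\|a_0\|_{\rC^3}\le2$. With $O'\coloneqq(-\frac\ell4,\frac\ell4)\times(-2,2)$, interior regularity yields
\begin{equation}\label{eq:interior}
\|z\|_{\rH^3(O')}\le T^C\big(\|f\|_2+\|f\|_{\rH^1(O)}\big).
\end{equation}
Let $z_\lambda(c)$ be the solution for $f=f_\lambda$, extended by zero. Observe that $f_\lambda$ vanishes on $O$ and that
\[
L_{\lambda,c}\big(z_\lambda(c)-z_\lambda(c')\big)=\lambda(\varrho_c-\varrho_{c'})z_\lambda(c').
\]
By \eqref{eq:embed} and \eqref{eq:interior}, the map $z_\lambda\colon\cB\to\rH^3(O')$ is bounded by $T^C$ and has Lipschitz constant at most $T^C$.

\textbf{Step 2: Cutting off in the middle of the layer.} Let $\chi(s)\coloneqq1$ for $s\le0$ and $\chi(s)\coloneqq\varphi(Ts)$ for $s\ge0$. Then
\begin{equation}\label{eq:commutator}
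L_{\lambda,c}(\chi z_\lambda(c))=f_\lambda+a_0k_\lambda(c),\qquad k_\lambda(c)\coloneqq2\chi'\partial_sz_\lambda(c)+\chi''z_\lambda(c).
\end{equation}
We define a function on $\R\times\T$ by
\[
F_\lambda(c)\coloneqq-\e^{-300T}\e^{-\kappa_\lambda y}\varphi(y)\,k_\lambda(c)\qquad(|y|\le\pi).
\]
On its support we have $|y|<2$ and $|s|\le2/T$. There, $\e^{-\kappa_\lambda y}\le\e^{202T}$ and $\omega_\lambda^{-1}\le\e^{4K/T}\le\e^T$. By Step~1, the assumptions of Proposition~\ref{prop:exact} are satisfied. With the resulting $c$ and $v_\lambda$, we set $\varrho\coloneqq\varrho_c$ and
\[
u_\lambda\coloneqq\chi z_\lambda(c)+\e^{300T}\e^{\kappa_\lambda y}\,\tilde\chi\,v_\lambda,\qquad\tilde\chi(s)\coloneqq\varphi(4s/\ell).
\]

\textbf{Step 3: Estimates.} We have $\varphi(y)=1$ in $\Omega$ and $\tilde\chi=1$ on the support of $k_\lambda(c)$. Thus, by \eqref{eq:conjugate} and \eqref{eq:commutator}, the terms with $k_\lambda(c)$ cancel, and the equation in (i) holds with
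\[
\tilde f_\lambda=\e^{300T}\e^{\kappa_\lambda y}a_0\big(2\tilde\chi'\partial_sv_\lambda+\tilde\chi''v_\lambda\big).
\]
The functions $\omega_\lambda^{-1}v_\lambda$ and $\omega_\lambda^{-1}\nabla v_\lambda$ have $\rL^2$-norm at most $T^C$ on $[-\ell,\ell]\times\T$, and $\tilde f_\lambda$ is supported in $\{\ell/4\le|s|\le\ell/2\}$. So, Proposition~\ref{prop:quasi}~(i) gives
\[
\|\tilde f_\lambda\|_{\rL^2(\Omega)}\le\exp(403T-j^2T/112)\le\e^{-N}.
\]
In the same way, (ii) follows from $\omega_\lambda\le\e^T$ on $[-\ell,\ell]$. If $f_\lambda=0$, then $z_\lambda(c)=0$. By Proposition~\ref{prop:quasi}~(i), (iii) and \eqref{eq:embed}, we have $|v_\lambda|\ge\omega_\lambda/4\ge\e^{-2}/4$ for $|s|\le1/K$. Integration over $[0,1/K]\times[0,1)$ proves (iii).
\end{proof}

\section{Proof of Theorem~\ref{thm:main} and a refinement}\label{sec:proof}

We describe solutions through their Taylor coefficients in $t$. In these terms, the re-expansion of an error in the frequencies $Z$ is a moment problem.

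\begin{lemma}\label{lem:moments}
Let $F_0,\dots,F_{N-1}\in\rL^2(\Omega)$ satisfy $\|F_n\|_2\le T^{2n}$. There are $f_\lambda$ in the span of these functions such that $\|f_\lambda\|_2\le\e^{0.03N}$ and $\sum_{\lambda\in Z}\lambda^nf_\lambda=F_n$ for $0\le n<N$.
\end{lemma}

\begin{proof}
Let $\nu\coloneqq jT$, $x_k\coloneqq1+k/\nu$ and $z_\lambda\coloneqq\lambda/T^2$. If $z_\lambda^{100}=\ii x_k$, then the Lagrange polynomial of degree $N-1$ for the node $z_\lambda$ is
\[
\sum_{n<N}\pi_{\lambda,n}z^n=\frac1{100}\sum_{l=0}^{99}\Big(\frac z{z_\lambda}\Big)^l\prod_{\substack{0\le k'<\nu\\k'\ne k}}\frac{z^{100}-\ii x_{k'}}{\ii(x_k-x_{k'})}.
\]
Therefore,
\[
\sum_n|\pi_{\lambda,n}|\le\frac{(3\nu)^{\nu-1}}{k!\,(\nu-1-k)!}\le\frac{(6\nu)^\nu}{\nu!}\le(6\e)^\nu\le\e^{0.03N}.
\]
Lagrange interpolation reproduces $z^n$ for $n<N$, so we can take $f_\lambda\coloneqq\sum_n\pi_{\lambda,n}T^{-2n}F_n$.
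\end{proof}

\begin{theorem}[Refined version of Theorem~\ref{thm:main}]\label{thm:general}
There are $a,\rho\colon\R^2\to[\frac12,2]$, equal to $1$ for $s\ge0$, such that $a$ is smooth and $\rho$ has the modulus of continuity \eqref{eq:modulus}, and there are real functions $u_n\in\rH^1(\Omega)$, $n\ge0$, that vanish for $s\ge0$, such that $u_0\ne0$,
\[
L_au_n=\rho\,u_{n+1}\ \text{ in }\Omega,\qquad\text{and}\qquad\sum_{n\ge0}\frac{|t|^{2n}}{(2n)!}\|u_n\|_{\rH^1(\Omega)}<\infty\quad(t\in\C).
\]
Consequently, $U_\pm\coloneqq\sum_n\frac{(\pm t^2)^n}{(2n)!}u_n$ are non-zero solutions to $\rho\,\partial_t^2U_\pm=\pm L_aU_\pm$ in $\R\times\Omega$ that vanish for $s\ge0$.
\end{theorem}

\begin{proof}
We now indicate the dependence of the parameters on $j$. The $j$-th layer is $\{|s+3/j|<j^{-2}\}$. These layers are disjoint and accumulate at $\{s=0\}$ from the left. Proposition~\ref{prop:layer} is applied to each of them after a translation in $s$.

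Fix a large $j_0$. For $j\ge j_0$ we construct coefficients $a^j,\rho^j$ that equal $1$ outside the layers $j_0,\dots,j$, and functions $u_n^j\in\rH^1(\Omega)$ that vanish for $s\ge-3/j+j^{-2}/2$. The errors $F_n^j\coloneqq L_{a^j}u_n^j-\rho^ju_{n+1}^j$ will satisfy
\begin{equation}\label{eq:induction}
\|F_n^j\|_{\rL^2(\Omega)}\le\e^{-N_j/2}\,T_{j+1}^{2n}\qquad(n\ge0).
\end{equation}

\textbf{Step 1: The first layer.} We apply Proposition~\ref{prop:layer} with $a=\rho=1$ and all $f_\lambda=0$. We pick one $\lambda\in Z_{j_0}$ and let $u_n^{j_0}\coloneqq\lambda^nu_\lambda$. Then $F_n^{j_0}=\lambda^n\tilde f_\lambda$ satisfies \eqref{eq:induction}, and $\|u_0^{j_0}\|_2\ge1$.

\textbf{Step 2: The next layer.} Let $j>j_0$ and write $T=T_j$, $N=N_j$. Since $N_{j-1}\ge N/3$, Lemma~\ref{lem:moments} and \eqref{eq:induction} for $j-1$ provide functions $f_\lambda$ with $\|f_\lambda\|_2\le1$ and
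\[
F_n^{j-1}+\e^{-N/8}\sum_{\lambda\in Z_j}\lambda^nf_\lambda=0\qquad(n<N).
\]
They are supported to the left of the $j$-th layer. For $n\ge N$, the left-hand side has norm at most
\[
T^{2n}+N\e^{-N/8}(2T^2)^n\le2^{1-N}(2T)^{2n}.
\]
We apply Proposition~\ref{prop:layer} to $a^{j-1}$, $\rho^{j-1}$ and $(f_\lambda)$, call the new coefficients $a^j$ and $\rho^j=\rho^{j-1}+\varrho^j$, and put
\[
u_n^j\coloneqq u_n^{j-1}+\e^{-N/8}\sum_{\lambda\in Z_j}\lambda^nu_\lambda.
\]
The coefficients have changed only where all $u_n^{j-1}$ vanish. Hence,
\[
F_n^j=F_n^{j-1}+\e^{-N/8}\sum_{\lambda\in Z_j}\lambda^n(f_\lambda+\tilde f_\lambda).
\]
Its norm is at most $(2^{1-N}+\e^{-N})(2T)^{2n}$, and \eqref{eq:induction} follows.

\textbf{Step 3: The coefficients.} Let $a$ and $\rho$ be the pointwise limits. For fixed $k$, the $\rC^k$-norm of $a^j-a^{j-1}$ is at most $C_kT_j^{10k-j}$. Thus, $a$ is smooth. The functions $\varrho^j$ have disjoint supports, and by \eqref{eq:varrho} we have
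\[
|\varrho^j(x)-\varrho^j(x')|\le4j^{15}\min(h_j,|x-x'|).
\]
Since $j=100\log_2(1/h_j)$, this gives the modulus of continuity \eqref{eq:modulus} for $\rho$.

\textbf{Step 4: The solution.} By Proposition~\ref{prop:layer}~(ii),
\[
\sum_{n\ge0}\frac{|t|^{2n}}{(2n)!}\|u_n^j-u_n^{j-1}\|_{\rH^1(\Omega)}\le N_j\exp\Big(-\frac{N_j}8+500T_j+2|t|T_j\Big).
\]
As $N_j=100jT_j$, this is summable in $j$ for every $t$. Therefore, $u_n\coloneqq\lim_ju_n^j$ exists in $\rH^1(\Omega)$ and the series in the statement converges. For $t=0$ and large $j_0$, the sum over $j>j_0$ is less than $1$, so that $u_0\ne0$. For fixed $n$, \eqref{eq:induction} shows that $L_au_n^j-\rho u_{n+1}^j=F_n^j$ tends to $0$. Hence, $L_au_n=\rho u_{n+1}$. Since the coefficients are real, we conclude by passing to real or imaginary parts.
\end{proof}

For the claim about the support in our main result, we use the following classical theorem \cite{AKS,GL}. If the coefficients of an elliptic equation in divergence form are real, symmetric and locally Lipschitz in a connected open set, then a weak solution that vanishes on a ball vanishes identically.

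\begin{proof}[Proof of Theorem~\ref{thm:main}]
We remove the density in Theorem~\ref{thm:general} through the change of variables
\[
\Theta(s,y)\coloneqq\Big(\int_0^s\rho(s',y)\dd s',\ y\Big).
\]
By \eqref{eq:varrho}, the entry $\int_0^s\partial_y\rho\dd s'$ of the Jacobian matrix $D\Theta$ is Lipschitz and bounded by $4/j_0$. Thus, $\Theta$ is a bi-Lipschitz $\rC^1$-diffeomorphism of $\R^2$ with determinant $\rho$. It maps $\Omega$ onto itself and is the identity for $s\ge0$. Define
\[
A\circ\Theta\coloneqq\rho^{-1}D\Theta\,\diag(a,1)\,D\Theta^\top.
\]
This matrix satisfies \eqref{eq:modulus} and is locally Lipschitz for $x_1<0$. For large $j_0$ it is uniformly close to the identity. The weak formulation shows that $\tilde u_n\coloneqq u_n\circ\Theta^{-1}$ satisfy $\Div(A\nabla\tilde u_n)=\tilde u_{n+1}$ in $\Omega$. Hence,
\[
\tilde U_\pm\coloneqq\sum_{n\ge0}\frac{(\pm t^2)^n}{(2n)!}\tilde u_n
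\]
solves \eqref{eq:ell} for the lower sign and \eqref{eq:wave} for the upper sign. Both functions vanish for $x_1\ge0$ and equal $\tilde u_0\ne0$ at $t=0$.

Suppose that $\tilde u_0$ vanished on a disc in $\Omega_-\coloneqq\Omega\cap\{x_1<0\}$. Then all $\tilde u_n$ would vanish on this disc, and the theorem quoted above would give $\tilde U_-=0$ in $\R\times\Omega_-$. This contradicts $\tilde u_0\ne0$.
\end{proof}

\begin{remark}\label{rem:single}
For each $\lambda\in\C$, the operator $L_a-\lambda\rho$ has a smooth real principal part and a bounded potential. It therefore has the unique continuation property \cite{AKS}, and so does $\Div(A\nabla\,\cdot)-\lambda$.
\end{remark}

\begin{remark}
Anisotropy is not essential. In smooth isothermal coordinates for $\diag(a,1)$ near the origin, the wave equation in Theorem~\ref{thm:general} becomes the acoustic equation $\hat\rho\,\partial_t^2U=\Div(\hat a\nabla U)$ with positive scalar coefficients, where $\hat a$ is smooth and $\hat\rho$ lies in every H\"older class.
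\end{remark}

\section{Controllability and open problems}\label{sec:open}

Let $L\coloneqq-\Div(A\nabla\,\cdot)$ be the self-adjoint operator in $\rL^2(\R^2)$. Given a disc $D$ and a time $t_0>0$, call a state reachable if it equals $w(t_0)$, where $\partial_t^2w+Lw=g$ with zero Cauchy data and a control $g\in\rL^2((0,t_0)\times D)$. For smooth $A$, Tataru's theorem implies that the reachable states are dense in $\rL^2$ of the region that the waves have had time to fill. This is the local controllability behind the boundary control method, and it breaks down for our coefficients.

\begin{corollary}
Let $A$ be as in Theorem~\ref{thm:main}. There are a disc $D$ and $t_0>0$ such that the closure of the reachable states does not contain $\rL^2(V)$ for any neighborhood $V$ of $\overline D$.
\end{corollary}

\begin{proof}
Let $U$ be the solution to \eqref{eq:wave} from Theorem~\ref{thm:main}, and let $f\in\rH^1(\R^2)$ be real and agree with $U(0,\cdot)$ for $|x|<\frac12$. Recall that $\partial_tU(0,\cdot)=0$. By finite speed of propagation, $\cos(t\sqrt L)f=U(t,\cdot)$ for $|x|+2|t|<\frac12$. Let $D$ have center $(\frac1{10},0)$ and radius $\frac1{10}$, and let $t_0\coloneqq\frac1{10}$. For $0\le t\le t_0$, the function $\cos(t\sqrt L)f$ vanishes on $D$, and so does its primitive $L^{-1/2}\sin(t\sqrt L)f$. By Duhamel's formula, all reachable states are orthogonal to $f$. However, $0\in\overline D\cap\supp f$.
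\end{proof}

Our construction leaves three questions open. First, the smooth coefficient $a$ supplies the second interpolation variable in Section~\ref{sec:control}. We do not know whether one can take $a=1$, which would give a counterexample for $\rho\,\partial_t^2-\Delta$ in the plane. Second, we have not optimized the exponent $15$, and our argument does not reach log-Lipschitz coefficients. Third, our solutions satisfy no boundary condition. It would be interesting to decide whether approximate controllability on a bounded planar domain with H\"older coefficients can fail for every finite time.

\end{document}
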